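# Compressing Interactive Communication Below the Input Length

Claude

*Autonomous unpublished manuscript*

## Abstract

Ghazi, Kamath and Sudan showed that the communication complexity and the information complexity of a permutation-invariant function are polynomially related, up to an additive $O(\log n)$. For a general function on $n$-bit inputs with information complexity $I$, the best known bound on communication has been $\min\{2^{O(I)},n+1\}$. We show that every protocol on $n$-bit inputs with information cost $I\ge1$, however long it is, can be simulated with $\widetilde O(n^{1/3}I^{2/3}+I^2)$ bits. Thus every function with communication complexity $R\ge\sqrt n$ has information complexity, and amortized communication complexity, $\widetilde\Omega(\sqrt R)$. The previous bound was $\Omega(\log R)$. For permutation-invariant functions, we reduce the additive term from $O(\log n)$ to $O((\log n)^{1/3+\gamma})$ for every $\gamma>0$.

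## 1 Introduction

In Yao's model of communication [Yao79], Alice holds $x\in\{0,1\}^n$, Bob holds $y\in\{0,1\}^n$, and they wish to compute $f(x,y)$ with high probability. The randomized communication complexity $\mathrm R(f)$ counts the bits they must exchange. The information complexity $\mathrm{IC}(f)$ measures how much they must learn about each other's inputs. It lower bounds $\mathrm R(f)$, and it captures the cost per copy of computing many copies of $f$ [BR14, Bra15].

The converse question is whether a protocol that reveals little can be made short. A protocol with information cost $I$ and length $C$ can be compressed to about $\sqrt{IC}$ bits, up to factors polylogarithmic in $C$ [BBCR13]. Much better bounds are known for independent inputs [Kol16, She18] and in terms of external information [BK18]. However, a protocol of nearly optimal information cost may be very long. Even the known bound on its number of rounds is exponential in $n$ [BS16].

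For general inputs, the only known bound that ignores the length is Braverman's $2^{O(I)}$ [Bra15]. It is tight if nothing is assumed about $n$ [GKR16, RS18]. In these separations the communication is at most logarithmic in the input length, and the range above this was left open (see [PP16]). As far as we know, nothing ruled out a function with $\mathrm{IC}(f)=O(\log n)$ and $\mathrm R(f)=\Omega(n)$.

Ghazi, Kamath and Sudan [GKS16] met this gap in their study of permutation-invariant functions, for which they proved $\mathrm R(f)\le\mathrm{poly}(\mathrm{IC}(f))+O(\log n)$. They observed that an additive term of $o(\log n)$ would give $\mathrm R(f)\le\mathrm{poly}(\mathrm{IC}(f))+o(n)$ for all functions, and they presented this as the obstacle to improving their theorem. We prove both improvements.

### 1.1 Compression in terms of the input length

**Theorem 1.1.** *Let $\mu$ be a distribution on $\{0,1\}^n\times\{0,1\}^n$, let $I\ge1$, and let $\pi$ be a protocol with information cost at most $I$ under $\mu$. For every $\varepsilon\in(0,1/4]$, the protocol $\pi$ can be $\varepsilon$-simulated with communication*
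$$\left(\frac{n^{1/3}I^{2/3}}{\varepsilon}+\frac{I^2}{\varepsilon^2}\right)\mathrm{polylog}(n/\varepsilon).$$

The bound does not depend on the length of $\pi$. Below, $\widetilde O$ and $\widetilde\Omega$ hide factors polylogarithmic in $n$.

**Corollary 1.2.** *Let $f$ be a total or partial Boolean function on $n$-bit inputs, and put $R=\mathrm R(f)$ and $I=\mathrm{IC}(f)+1$.*

1. *$R=\widetilde O(n^{1/3}I^{2/3}+I^2)$. In particular, $R\le\mathrm{poly}(I)+O(n^{1/3+\gamma})$ for every fixed $\gamma>0$.*
2. *For every $k$, computing $k$ copies of $f$ with error at most $1/4$ on each copy requires $k\big(\widetilde\Omega(\min\{\sqrt R,\ R^{3/2}/\sqrt n\})-1\big)$ bits.*

So every communication lower bound of $n^{1/3+\Omega(1)}$, however it is proved, gives a polynomial lower bound on information and on amortized communication. By [GKR16], some dependence on $n$ is necessary. We do not know whether a polylogarithmic dependence suffices for Boolean functions.

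### 1.2 Permutation-invariant functions

A function is *permutation-invariant* if applying the same permutation to the coordinates of $x$ and $y$ preserves its value. Work after [GKS16] has compared the quantum and classical complexity of such functions [GHYY24, HY26]. We return to the comparison with information.

**Theorem 1.3.** *For every fixed $\gamma>0$ and every total or partial permutation-invariant $f$,*
$$\mathrm R(f)\le\mathrm{poly}(\mathrm{IC}(f)+1)+O\big((\log n)^{1/3+\gamma}\big).$$

### 1.3 Overview of Proofs

Each player can estimate the probability of the next bit of $\pi$, and the information cost bounds the total squared difference between the two estimates. As in [BBCR13], we cut a run into *epochs* so short that a publicly sampled path can be corrected to the true law by rejection sampling. The difficulty is to agree on where an epoch ends.

Each player privately *beeps* at a rate that grows with the distance of her estimate from the public one. Usually the other player could have beeped at the same place. A hash then identifies that place and reveals almost nothing. But about $I$ beeps are unexpected, and naming one of them can cost $n$ bits. We call this naming cost the *surprise* of the beep.

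If the surprise is at most a threshold $\theta$, we pay it, for a total of $\theta I$. Otherwise the player proposes a path that follows her own strategy for a while after the beep, and the epoch ends at a later place that both players can name. Stopping at a place between the two players' own stopping points is an idea from [Kol16, She18, BK18].

She cannot tell in advance whether her beep is unexpected, so she pays for such a proposal at every beep of large surprise. To make these rare, the players announce expected beeps on throwaway paths. Each announcement shrinks the set of possible inputs, and only $2n$ bits can be gained in this way. They continue while they gain $\theta^2$ bits per bit of information spent, which costs $n/\theta^2$ in total. This step is in the spirit of the graph decomposition of [ABS15]. The two costs balance at $\theta=(n/I)^{1/3}$.

The result is a protocol with polynomially many rounds, which we compress by a recursion on its rounds. For Theorem 1.3, we reduce a permutation-invariant function to a problem whose inputs are the two Hamming weights.

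### 1.4 Roadmap of this paper

Section 2 contains definitions and tools. Section 3 proves Theorem 1.1 and Corollary 1.2, Section 4 proves Theorem 1.3, and Section 5 lists open questions.

## 2 Preliminaries

### 2.1 Notations and Definitions

Logarithms are to base 2. We write $D(P\|Q)$ for relative entropy, and $h^2(P,Q)=\sum_z(\sqrt{P(z)}-\sqrt{Q(z)})^2$. We use these standard facts:

- $h$ is a metric and does not increase under maps, and $h^2$ is subadditive over product distributions.
- $h^2\le D$, and $h^2$ is at most twice the total variation distance.
- If $P\le VQ$ pointwise, then $D(P\|Q)=O(1+\log V)\,h^2(P,Q)$.

### 2.2 Communication and Information Complexity

Protocols are finite and may use public and private coins. The transcript $\Pi$ includes the public coins and determines the output. The *information cost* under $\mu$ is $I(X;\Pi\mid Y)+I(Y;\Pi\mid X)$, where $(X,Y)\sim\mu$.

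$\mathrm R(f)$ is the least communication of a protocol with error at most $1/3$ on each input where $f$ is defined. $\mathrm{IC}(f)$ is the infimum, over such protocols, of the largest information cost under any $\mu$.

A protocol *$\varepsilon$-simulates* $\pi$ if the players output transcripts $\Pi_A,\Pi_B$ such that $(X,Y,\Pi_A,\Pi_B)$ is $\varepsilon$-close in total variation to $(X,Y,\Pi,\Pi)$.

We will bound information cost by charging messages. For a message $Z$, let $P$ be its law given the sender's input and the preceding transcript. Let $G$ be any law determined by the receiver's input and the preceding transcript.

**Lemma 2.1.** *Let $0<\delta\le1/2$. The information cost is at most the expected total charge if each message is charged in one of the following ways.*

(a) *Charge $D(P\|G)$, or charge $\log(1/G(Z))$. In particular, a message may be charged its length. A bit with a default value may be charged $2\delta$ when it takes that value and $\log(1/\delta)$ otherwise.*

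(b) *If $Z$ takes $\delta^{-O(1)}$ values, charge $O(\log(1/\delta))\,(h^2(P,G)+\delta)$.*

(c) *If the receiver can compute $Z$ beforehand except with probability $\alpha$, charge $H(\alpha)+\alpha n$, where $H$ is the binary entropy.*

*Proof.* By the chain rule, a message of Alice contributes $I(X;Z\mid Y,\text{past})\le\mathbb E\,D(P\|G)\le\mathbb E\log(1/G(Z))$. This gives (a). For (b), apply (a) with $(1-\delta)G+\delta\cdot\text{uniform}$.

For (c), Bob's private coins are independent of $(X,Z)$ given $Y$ and the past, so we may condition on them. Revealing whether his guess is right costs $H(\alpha)$. If it is right he learns nothing more, and otherwise he learns at most $n$ bits. ∎

### 2.3 Some Useful Protocols

Suppose Alice holds an element and Bob holds a list of at most $k$ elements. By hashing, they can test membership with error $\alpha$ and $O(\log(k/\alpha))$ bits. If the answer is yes, Bob learns the element. Binary search with such tests compares two $\ell$-bit numbers with $O(\log\ell\cdot\log(\ell/\alpha))$ bits.

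**Lemma 2.2** ([BR14]). *Suppose Alice holds a law $P$ and Bob holds a law $Q$. With $O(D(P\|Q)+\log(1/\alpha)+1)$ expected bits, Alice can sample from $P$ so that Bob obtains the same sample except with probability $\alpha$.*

## 3 Compression in Terms of the Input Length

### 3.1 Proof of Theorem 1.1

The theorem follows from two lemmas. The first is the main step.

**Lemma 3.1.** *In the setting of Theorem 1.1, suppose $I\le n$. Then $\pi$ can be $O(\varepsilon)$-simulated by a protocol with $\mathrm{poly}(n/\varepsilon)$ rounds and information cost $(n^{1/3}I^{2/3}+I^2/\varepsilon)\,\mathrm{polylog}(n/\varepsilon)$. The simulated transcript is determined by the new transcript.*

**Lemma 3.2.** *An $r$-round protocol with information cost at most $I$, where $I\ge1$, can be $O(\varepsilon)$-simulated with $(I/\varepsilon)\,\mathrm{polylog}(rI/\varepsilon)$ bits.*

Lemma 3.2 is a bound of the kind discussed in [BGKR18]. It cannot be applied to $\pi$ directly, since $\log r$ may exceed $n$. We defer both proofs.

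*Proof of Theorem 1.1.* If $I>n$, the players exchange their inputs. Otherwise, apply the two lemmas in turn and rescale $\varepsilon$. ∎

*Proof of Corollary 1.2.* By Yao's minimax principle, there is a distribution $\mu$ under which error $1/3$ requires $R$ bits. A constant number of repetitions gives a protocol with error $1/4$ and information cost $O(I)$. Theorem 1.1 with $\varepsilon=1/12$ gives the first bound of part 1. For the second bound, use the first when $I\le n^\gamma$, and use $R\le n+1$ otherwise.

For part 2, a $C$-bit protocol for $k$ copies gives a protocol for one copy with the same error and information cost at most $C/k$ under $\mu$ [BR14]. Apply Theorem 1.1 to it. ∎

### 3.2 Epochs

We begin the proof of Lemma 3.1. Assume $n\ge2$. With sufficiently large absolute constants $C$, chosen from left to right, put
$$\delta=(\varepsilon/n)^{C},\qquad \Lambda=C\ln(1/\delta),\qquad K=C\Lambda^2.$$
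Also put
$$L=I/\varepsilon,\qquad\theta=(n/I)^{1/3},\qquad N=\lceil Kn/\varepsilon\rceil.$$
In Sections 3.2–3.4, $\lesssim$ hides a factor $\mathrm{polylog}(n/\varepsilon)$.

**Smoothing.** Alice can send the public coins at no information cost. So we may assume that $\pi$ has only private coins and a fixed length.

Following [BBCR13], replace each bit by many independent copies, each correct with probability $1/2+1/(2K)$, and continue from their majority. Given the intended bits and the majorities, the copies are independent of the inputs. As the number of copies grows, the decoded transcript therefore converges to the original one, and the information cost is at most $I+o(1)$.

We may thus assume that $\pi$ is a binary tree of fixed depth, that all next-bit probabilities are within $1/(2K)$ of $1/2$, and that the information cost is at most $2I$.

At each node, let $p_x$, $q_y$ and $m$ be the probabilities that the next bit is 1 given $X=x$, given $Y=y$, and given neither. For inputs outside the support, use $1/2$. The true probability is $p_x$ at Alice's nodes and $q_y$ at Bob's. Put $u=p_x-m$ and $v=q_y-m$ at all nodes.

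Apply the chain rule and Pinsker's inequality to the information cost, and to $I(X;\Pi)+I(Y;\Pi)\le2n$. Summing along a run of $\pi$, we get
$$\mathbb E\sum(u-v)^2\le2I,\qquad\mathbb E\sum(u^2+v^2)\le2n.\tag{1}$$

**Runs.** Fix $(x,y)$ and a starting node. A *run* is a path from this node to a leaf, with an independent uniform *mark* $\xi_t\in[0,1]$ at each step $t$. To keep alphabets finite, we take the marks from a grid so fine that its effect on every estimate is negligible.

Let $\mathsf P$ be the true law of the run, and let $\mathsf M$ be the law that uses $m$ at every step. Write $u_t,v_t$ for the values at the node from which step $t$ is taken, and put
$$A_t=\sum_{i\le t}u_i^2,\qquad B_t=\sum_{i\le t}v_i^2,\qquad J_t=\sum_{i\le t}(u_i-v_i)^2.$$
Up to time $t$, the density of $\mathsf P$ with respect to $\mathsf M$ is $a_tb_t$. Here $a_t$ is the product of the likelihood ratios of Alice's steps, which she knows, and $b_t$ is the same product for Bob.

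**Beeps.** Step $t$ is a *candidate* for $x$ if $\xi_t<Ku_t^2$. Let $\sigma_x$ be the first step at which one of the following holds:

1. $KA_t\ge\Lambda$;
2. $|\ln a_t|\ge1/2$;
3. at least $8\Lambda$ candidates have occurred;
4. a leaf is reached.

The *list* $\mathcal L_x$ consists of $\sigma_x$ and the candidates before it.

At each candidate, Alice tosses a private coin that succeeds with probability $\frac12(1-\xi_t/(Ku_t^2))^2$. Her *beep* $\tau_x$ is the first success, or $\sigma_x$ if that is earlier. Let $\beta_x$ be the law of $\tau_x$ given the run. It is supported on $\mathcal L_x$.

Bob's objects are defined symmetrically. Stopping times refer to the run together with these private coins. Put
$$\sigma=\min(\sigma_x,\sigma_y),\qquad\tau=\min(\tau_x,\tau_y),\qquad e=\mathbb E_{\mathsf M}J_\sigma.$$

We have $|\mathcal L_x|\le9\Lambda$. For $t\le\sigma_x$ we have $KA_t\le\Lambda+1$ and $a_t\in[0.6,1.7]$. In particular, $\mathsf P$ and $\mathsf M$ agree within a factor of 4 up to time $\sigma$.

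**Lemma 3.3.** (a) *Except with $\mathsf M$-probability $O(\delta)$, the step $\tau$ is the last step or is a candidate for $x$ or $y$.*

(b) $\mathbb E_{\mathsf M}\,h^2(\beta_x,\beta_y)\lesssim e+\delta$.

*Proof.* Call the outcome *regular* if neither player stops by rule 2 or 3, and both $KA_{\tau_x}$ and $KB_{\tau_y}$ are at most $\Lambda/4+1$. We first show that this fails with probability $O(\delta)$.

The increments of $\ln a_t$ have size at most $3|u_t|$ and conditional mean $O(u_t^2)$. Since $A_{\sigma_x}\le(\Lambda+1)/K$, Azuma's inequality bounds the probability of rule 2 by $e^{-\Omega(K/\Lambda)}$.

Given the path, the marks are independent, and the expected number of candidates before rule 1 applies is at most $\Lambda+1$. So rule 3 has probability $e^{-\Omega(\Lambda)}$.

Averaged over its mark, step $t$ gives a success with probability $Ku_t^2/6$. So the probability of no success by the time $KA_t$ reaches $\Lambda/4$ is at most $e^{-\Lambda/24}$.

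In a regular outcome a beep cannot be forced by rule 1, which proves (a).

For (b), let $\lambda\ge\lambda'$ be the two numbers $Ku_t^2$ and $Kv_t^2$. Both coins at step $t$ have bias at most $1/2$, so their squared Hellinger distance is at most twice the squared difference of the square roots of the biases. Its average over $\xi_t$ is at most
$$\int_0^1\big((1-\xi/\lambda)_+-(1-\xi/\lambda')_+\big)^2d\xi=\frac{(\lambda-\lambda')^2}{3\lambda}\le\frac43K(u_t-v_t)^2.$$
Given the run, $\min(\tau_x,\sigma)$ and $\min(\tau_y,\sigma)$ are the same function of the players' respective independent coins before $\sigma$. By subadditivity, their laws have expected squared distance $O(Ke)$.

It remains to bound the probability that $\tau_x>\sigma$; the case of $\tau_y$ is symmetric. In a regular outcome with $\tau_x>\sigma$, we have $KA_\sigma\le\Lambda/4+1$ and $KB_\sigma\ge\Lambda$. This forces $KJ_\sigma\ge1$, which has probability at most $Ke$. The triangle inequality finishes the proof. ∎

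Call a beep *shared* if it lies in the other player's list. If $t\notin\mathcal L_y$ then $\beta_y(t)=0$, so
$$\mathsf M[\text{some beep is not shared}]\le\mathbb E_{\mathsf M}\,h^2(\beta_x,\beta_y)\lesssim e+\delta.\tag{2}$$

**Surprise.** The players will maintain public sets $S_A\ni x$ and $S_B\ni y$, which are fixed during an epoch. The *surprise* of Alice's beep is $s_A(\tau_x)$, where
$$s_A(t)=\log\frac{|S_A|}{|\{x'\in S_A:t\in\mathcal L_{x'}\}|}.$$
It is at most $n$, and it is determined by time $\tau_x$. Since $\sum_t2^{-s_A(t)}\le9\Lambda$, Alice can announce her beep on a public run at charge $s_A(\tau_x)+O(\log\Lambda)$. Define $s_B$ symmetrically, and put
$$g=\mathbb E_{\mathsf M}\big[s_A(\tau_x)\,\mathbf 1[\tau_x\in\mathcal L_y]+s_B(\tau_y)\,\mathbf 1[\tau_y\in\mathcal L_x]\big].$$

A beep is *heavy* if its surprise exceeds $\theta$. The first beep $\tau$ is *hidden* if it is heavy and not shared. If $\tau_x=\tau_y$, the beep is shared, so a hidden beep has a unique owner.

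**The end of an epoch.** If $\tau$ is not hidden, the epoch ends at $T=\tau$. Suppose now that $\tau$ is hidden and belongs to Alice. The case of Bob is symmetric throughout.

Sort all $2^n$ inputs $y'$ by $\sigma_{y'}$, breaking ties lexicographically. The sorted times $\sigma^0\le\dots\le\sigma^{2^n-1}$ are stopping times. Let $j$ be the position of $y$. For a dyadic interval $D\subseteq\{0,\dots,2^n-1\}$, put $\sigma^D=\sigma^{\min D}$ and
$$W(D)=\mathsf M[\,j\in D\mid\text{the run up to }\sigma^D\,].$$
Let $\eta=\delta^3e^{-5(L+1)}$. Order the dyadic intervals by their least element, and then by size. The first $\lceil\eta^{-3}\rceil$ intervals with $W(D)\ge\eta$ are *selected*. Bob knows them, and whether $D$ is selected is determined by time $\sigma^D$.

Alice knows $i=|\{y':\sigma_{y'}<\tau\}|$, and $i\le j$. Split $\{i,\dots,2^n-1\}$ into at most $n+1$ dyadic *pieces*: the singleton $\{i\}$, followed by the right siblings of $\{i\}$ and of its ancestors. Set $T=\sigma^D$ for the first selected piece $D$. If no piece is selected, let $T$ be the last step.

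The pieces are determined at time $\tau$, and $\sigma^D\ge\tau$ for each of them. Hence $T\ge\tau$ is a stopping time.

Finally, let $\rho_\ell$ be the first step $t$ with $A_t-A_\tau\ge\ell$, or the last step if there is none.

**Lemma 3.4.** (a) *On a public run with a hidden beep of Alice, both players can learn $T$ with $\lesssim L$ bits.*

(b) *The $\mathsf P$-probability that Alice has a hidden beep and $\sigma_y<\min(T,\rho_L)$ is at most $\delta$.*

*Proof.* (a) Bob forms the set of all selected intervals, their ancestors and the root. Its size is $O(n\eta^{-3})$. By binary search with membership tests, he learns the smallest member that contains $i$. If this is not $\{i\}$, Alice tells him which of its children contains $i$.

He now knows every piece that could be selected. He tells Alice the position of the first selected piece among her pieces.

(b) If $T>\sigma_y$, then the piece containing $j$ is not selected. The event that $D$ is the $k$-th piece is determined by time $\sigma^D$. So the $\mathsf M$-probability that the $k$-th piece contains $j$ and has $W<\eta$ is at most $\eta$.

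Also $\mathbb E_{\mathsf M}\sum_DW(D)=n+1$. So more than $\eta^{-3}$ intervals have $W\ge\eta$ with probability at most $(n+1)\eta^2$. The event $F$ in (b) therefore has $\mathsf M(F)\le2(n+1)\eta$.

The event $F$ is determined at time $\sigma_y$, and on it $A_{\sigma_y}\le L+1$. The process $a_t^2e^{-5A_t}$ is an $\mathsf M$-supermartingale. By Cauchy–Schwarz,
$$\mathsf P(F)=\mathbb E_{\mathsf M}[a_{\sigma_y}b_{\sigma_y}\mathbf 1_F]\le2\sqrt{e^{5(L+1)}\,\mathsf M(F)}\le\delta.\qquad∎$$

Define a law $\mathsf P_\ell$ on runs stopped at $T$ as follows. Steps up to $\tau$ follow $\mathsf P$. After a hidden beep of Alice, her steps follow $p_x$ up to $\rho_\ell$, Bob's steps follow $q_y$ up to $\sigma_y$, and all other steps follow $m$. The parameter $\ell$ may depend on the run up to $\tau$.

Put $T^*=\min(T,\sigma_y,\rho_L)$ after a hidden beep of Alice, and $T^*=T$ if there is no hidden beep. Then $\mathsf P_L$ agrees with $\mathsf P$ up to $T^*$. The epoch *fails* if $T^*<T$.

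We will use one more observation. Since $B_{\sigma_y}\le1/4$, for every $\ell\ge1$,
$$\rho_\ell<T\ \text{ and }\ \rho_\ell\le\sigma_y\quad\Longrightarrow\quad J_{\rho_\ell}\ge\ell/4.\tag{3}$$
With Lemma 3.4(b), this gives
$$\Pr[\text{the epoch fails}]\le4\,\mathbb E J_{T^*}/L+2\delta.\tag{4}$$

### 3.3 Sampling one epoch

Every use of hashing will have error at most $\delta^{10}$. The whole protocol will be stopped after $\delta^{-3}$ rounds, and no single charge will exceed $1/\delta$. Hashing errors therefore change the output law and the expected total charge by $O(\delta)$. By Lemma 2.1(c), the total charge for announcing values that the receiver has already learned is also $O(\delta)$. We ignore both effects from now on.

To *offer* her beep on a public run, Alice sends a hash of $\tau_x$. Bob says whether it matches an element of $\mathcal L_y$, and if so announces that element. Alice aborts if he is wrong. Thus the beep becomes public exactly when it is shared.

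Charge the hash by Lemma 2.1(b), taking $G$ to be the image of $\beta_y$. Charge Bob's reply as a bit with default value "yes". By Lemma 3.3 and (2), an offer on a run from $\mathsf M$ has expected charge $\lesssim e+\delta$.

**Lemma 3.5.** *There is a protocol that publicly produces a run stopped at $T$ with law $\mathsf P_L$, and reports whether the epoch failed. For each $(x,y)$, its expected number of rounds is $\lesssim1$ and its expected charge is*
$$\lesssim(\theta+L)(e+\delta)+g/\theta+\theta\,\mathbb EJ_{T^*}+n\delta.$$

*Proof.* The players repeat independent trials until one accepts. A public coin gives each trial one of three types, uniformly at random.

**Type 0: no hidden beep.** Draw a public run from $\mathsf M$. Both players draw and offer their beeps. A beep that is neither shared nor heavy is announced.

If neither beep is now public, reject. If exactly one is public, the other player says whether his or her own beep came first, and the trial rejects if so. In the remaining cases $\tau$ is public and is not hidden.

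Alice then passes with probability $a_\tau/2$, and Bob passes with probability $b_\tau/2$. The trial accepts if both pass. Each outcome without a hidden beep is accepted with a quarter of its $\mathsf P$-probability.

The offers have expected charge $\lesssim e+\delta$. The announcements and the ordering bit occur only if some beep is not shared. By (2), they have expected charge $\lesssim\theta(e+\delta)$.

For Alice's passing bit, let $a'_t$ be defined like $a_t$ with $q_y$ in place of $p_x$. Use Lemma 2.1(b), with $G$ the coin of bias $\min(a'_\tau,2)/2$. Since $a_\tau\le1.7$, the squared Hellinger distance is $O((\sqrt{a_\tau}-\sqrt{a'_\tau})^2)$. Moreover,
$$\mathbb E_{\mathsf M}\big(\sqrt{a_\tau}-\sqrt{a'_\tau}\big)^2\le D(a_\tau\mathsf M\,\|\,a'_\tau\mathsf M)=O\big(\mathbb E_{\mathsf M}[a_\tau J_\tau]\big)=O(e).$$
Bob's passing bit is symmetric.

**Type A: a hidden beep of Alice.** Alice privately generates a run from $\mathsf M$ up to her beep $\tau_x$. If the beep is not heavy, she rejects. Otherwise, she sets
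$$\ell=\min\{s_A(\tau_x)/\theta,\ L\}\ge1.$$
She continues the run, using $p_x$ on her own steps until $A_t-A_{\tau_x}\ge\ell$, and using $m$ on all other steps. She sends the whole run to Bob, without saying where her beep is.

Bob draws his beep on this run. The players reject if $\tau_x\in\mathcal L_y$. Otherwise they compare the beeps, and reject if $\tau_y<\tau_x$. The comparison takes $\lesssim1$ bits, because both beeps lie in the public union of all lists, which has size at most $2^{n+1}\cdot9\Lambda$.

They then find $T$ by Lemma 3.4 and announce it. Alice passes with probability $a_\tau/2$, and Bob passes with probability $b_{\min(T,\sigma_y)}/2$. The density of $\mathsf P_\ell$ with respect to Alice's proposal is $a_\tau b_{\min(T,\sigma_y)}$. So each outcome with a hidden beep of Alice is accepted with a quarter of its $\mathsf P_\ell$-probability.

Charge Alice's first message by relative entropy. Take $G$ to be "reject" with probability $1-\delta$, and a run from $\mathsf M$ otherwise. Given the run up to $\tau_x$, her continuation has relative entropy $O(\ell)$ from $\mathsf M$. Hiding her private coins can only decrease relative entropy. So this message and the membership test have expected charge
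$$\lesssim\delta+\mathbb E_{\mathsf M}\big[\ell\cdot\mathbf 1[\tau_x\text{ is heavy}]\big]\lesssim g/\theta+L(e+\delta).$$
Here shared beeps give the first term, and (2) gives the second. The remaining messages occur only when $\tau_x$ is not shared, and their charge is then $\lesssim L$.

**Type B** is symmetric to Type A.

Each trial accepts with probability $1/12$, and the accepted outcome has law $\mathsf P_\ell$. It remains to correct this law to $\mathsf P_L$.

**The correction.** Suppose the accepted outcome has a hidden beep of Alice, $\ell<L$, and $T>\rho_\ell$. Alice says so and announces $\tau$. The players keep the run up to $\tau$, and resample the rest from $\mathsf P_L$ conditioned on $T>\rho_\ell$. The laws $\mathsf P_\ell$ and $\mathsf P_L$ agree up to $\rho_\ell$, so the final outcome has law $\mathsf P_L$.

To resample, they repeat the following step. Alice sends a continuation that uses $p_x$ on her own steps up to $\rho_L$, and $m$ elsewhere. They find $T$. They accept if $T>\rho_\ell$ and Bob passes a coin of bias $b_{\min(T,\sigma_y)}/(4b_\tau)$.

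Let $z$ be the probability of $T>\rho_\ell$ given the run up to $\tau$. Resampling is needed with probability $z$, and then takes $4/z$ repetitions in expectation. Each repetition has charge $\lesssim L$. A hidden beep has probability $\lesssim e+\delta$ by (2). So resampling has expected charge $\lesssim L(e+\delta)$.

Announcing $\tau$ costs $\theta\ell+O(\log\Lambda)$, where $\theta\ell\le n$. If $\rho_\ell\le\sigma_y$ in the final outcome, then $\rho_\ell\le T^*$, and (3) gives $\ell\le4J_{T^*}$. Otherwise the event of Lemma 3.4(b) has occurred. So the announcement has expected charge $\lesssim\theta\,\mathbb EJ_{T^*}+n\delta$.

Finally, after a hidden beep, two more bits tell the players whether $T^*<T$. Adding the charges proves the lemma. ∎

### 3.4 Proof of Lemma 3.1

Start at the root with $S_A=S_B=\{0,1\}^n$. At each stage, let $\bar e$ and $\bar g$ be the expectations of $e$ and $g$ under the posterior of $(X,Y)$ given the public transcript. Both players know these numbers.

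- If $\bar g>\theta^2(\bar e+\delta)$, the players *probe*. They draw a public run from $\mathsf M$ and offer their beeps. If $\tau_x$ is shared, they replace $S_A$ by $\{x'\in S_A:\tau_x\in\mathcal L_{x'}\}$, and they treat $S_B$ likewise. The current node does not change.
- Otherwise, they sample an epoch by Lemma 3.5 and move to its last node.

They stop at a leaf and output it. They abort after a failed epoch, after $N$ epochs, or after $\delta^{-3}$ rounds.

**Probes.** A probe decreases $\log|S_A|+\log|S_B|$ by $\bar g$ in expectation, and the total decrease is at most $2n$. Its expected charge is $\lesssim\bar e+\delta<\bar g/\theta^2$. So all probes together have expected charge $\lesssim n/\theta^2$. Their expected number is $O(n/\delta)$.

**A coupling.** Concatenate the sampled epochs, cutting each at $T^*$. If the protocol aborts, continue independently according to $\mathsf P$. Given the whole history, each segment has the true law up to a stopping time. So the resulting marked path $\Omega$ is an exact run of $\pi$ on $(X,Y)$, with independent uniform marks. Unless it aborts, the protocol outputs the leaf of $\Omega$.

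**The probability of aborting.** The segments are disjoint, so (1) gives
$$\mathbb E\sum_{\text{epochs}}J_{T^*}\le2I.\tag{5}$$
By (4), some epoch fails with probability at most $8I/L+2N\delta=O(\varepsilon)$.

By Lemma 3.3(a), except with probability $O(N\delta)$, every epoch that does not reach a leaf contains a candidate. By (1), the expected number of candidates on $\Omega$ is at most $2Kn$. So the limit of $N$ epochs is reached with probability $O(\varepsilon)$.

The expected number of rounds is $\lesssim N+n/\delta$. So the limit on rounds is reached with probability $O(\delta)$.

**The charge of the epochs.** We claim that
$$\mathbb E\sum_{\text{epochs}}e\lesssim I.\tag{6}$$
For each epoch, call the steps of $\Omega$ from its start up to its time $\sigma$ its *window*. Since $e\le4\,\mathbb E_{\mathsf P}J_\sigma$, it suffices to bound the expected sum of $(u_t-v_t)^2$ over all windows.

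Fix a step $t$. Let $R_t$ be the longest interval ending at $t$ on which $K\sum(u^2+v^2)\le2\Lambda+2$. Every epoch whose window contains $t$ starts in $R_t$, and all but the last of these epochs lie inside $R_t$.

Outside the event of probability $O(N\delta)$ above, the number of these epochs is therefore at most one more than the number of candidates in $R_t$. Given the path, the expected number of such candidates is at most $2\Lambda+2$. So (1) bounds the expected sum by $O(\Lambda I)$. The exceptional event contributes $O(N^2\delta)$, because $J_\sigma\le1$. This proves (6).

Every epoch starts with $\bar g\le\theta^2(\bar e+\delta)$. By Lemma 3.5, (5) and (6), the epochs have total expected charge $\lesssim(\theta+L)I$. The information cost is therefore
$$\lesssim\frac n{\theta^2}+\theta I+LI=2n^{1/3}I^{2/3}+\frac{I^2}\varepsilon.\qquad∎$$

### 3.5 Proof of Lemma 3.2

Let Alice send the public coins, and pad the protocol to $2^d$ alternating rounds, where $2\le d=O(\log 2r)$. In this section $\delta=(\varepsilon/(dI))^C$.

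An *instance of height $j$* has $2^j$ rounds and a fixed speaking order. At each partial transcript, each player holds a law for the next message, and the speaker's law is the true one.

For a transcript $\omega$, let $a$ and $b'$ be the products of Alice's probabilities for her own messages and for Bob's messages. Define $b$ and $a'$ likewise for Bob. The true law is $P=ab$, Alice knows $P_A=ab'$, and Bob knows $P_B=a'b$. The *cost* of the instance is
$$\kappa=D(P\|P_A)+D(P\|P_B).$$
It is additive over parallel copies. It also equals the cost of the first half of the rounds plus the expected cost of the second half.

For the given protocol, let each player use the conditional law of the next message given his or her input. This is an instance of height $d$, whose cost $\kappa_0$ satisfies $\mathbb E\kappa_0\le I$.

We sample from $P$ recursively. At height 0 we use Lemma 2.2. At larger heights we make an attempt, and repair it if it fails.

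**The attempt.** Call $\omega$ *balanced* if
$$|\lfloor\log a\rfloor-\lfloor\log a'\rfloor|\le2\quad\text{and}\quad|\lfloor\log b\rfloor-\lfloor\log b'\rfloor|\le2.$$
For a transcript known to both players, this can be tested with $O(\log(1/\delta))$ bits. If it holds, Alice also learns $\lfloor\log b\rfloor$.

If $\omega$ is unbalanced, then $P/P_A$ or $P/P_B$ lies outside $[1/4,4]$. Since $h^2\le D$, we get $P(\text{unbalanced})\le4\kappa$.

We next describe a *draw*, which uses $O(\log(1/\delta))$ bits. It outputs each balanced $\omega$ with probability $P(\omega)/8$, and otherwise outputs nothing.

Let $\mathcal T$ be the set of transcripts. As in [BR14], take $\lceil|\mathcal T|\ln(1/\delta)\rceil$ public uniform points of $\mathcal T\times[0,1]$. Alice takes the first point under the graph of $P_A$. Bob lists the points under $64P_B$. His list has expected size $O(\log(1/\delta))$, and it contains Alice's point whenever her transcript is balanced.

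They test membership, and then test balance. Bob passes with probability $b/2^{\lfloor\log b\rfloor+1}$, and Alice passes with probability $2^{\lfloor\log b\rfloor+1}/(8b')$. Both numbers are at most 1, and their product times $P_A$ is $P/8$.

Let $z=1/(Cd^2)$, and make $k=O(z^{-2}\log(1/\delta))$ draws. If $S$ of them succeed, output a uniformly random successful draw with probability $\min\{1,8(1-z)S/k\}$. By a Chernoff bound, the minimum changes the law by at most $\delta$.

Up to this error, the attempt outputs each balanced $\omega$ with probability $(1-z)P(\omega)$. It fails with some probability $\phi\in[z,z+4\kappa]$.

**The repair.** Generate independent samples from $P$. Keep a sample with probability 1 if it is unbalanced, and with probability $z$ if it is balanced. Output the first sample kept. Each sample is kept with probability $\phi$, so the attempt and the repair together produce exactly the law $P$.

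The samples are generated in batches. After $t$ samples, the next batch has size $\max(1,\lfloor t/d\rfloor)$. A batch runs that many copies of the instance in parallel, using two recursive calls of height $j-1$: one for the first halves, and one for the second halves.

**The analysis.** If the first sample kept has number $\Gamma$, then at most $(1+1/d)\Gamma$ samples are generated, in $O(d\log(1+\Gamma))$ batches. Since $\mathbb E\Gamma=1/\phi\le1/z$, the expected number of batches is at most some $Y=O(d\log(2/z))$. For large $C$, we have $2Yz\le1/2$.

A call of cost $\kappa$ therefore has the following properties in expectation:

- It makes at most $2Y\phi\le1/2+8Y\kappa$ recursive calls.
- These calls have total cost at most $\phi\cdot(1+1/d)\phi^{-1}\kappa=(1+1/d)\kappa$.
- It uses $O(k\log(1/\delta))$ bits outside these calls.

At every depth of the recursion, the expected total cost is thus at most $3\kappa_0$. By induction on the depth, the expected number of calls at that depth is at most $1+48Y\kappa_0$. The expected communication is $I\cdot\mathrm{poly}(d,\log(1/\delta))$.

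Abort at $1/\varepsilon$ times this amount. Each subroutine errs with probability $O(\delta)$, and the number of subroutines is at most the communication bound. So the total error is $O(\varepsilon)$. ∎

## 4 Permutation-Invariant Functions

We prove Theorem 1.3. Write $\Delta$ for the Hamming distance between $x$ and $y$. We use the following lower bound.

**Lemma 4.1** ([GKS16, Lemma 3.3]). *Suppose $|x|=a$ and $|y|=b$, and that the distances $c-g$ and $c+g$ are both attainable. Distinguishing them has information complexity*
$$\Omega\left(\max\left\{\frac{\min\{a,b,c,n-a,n-b,n-c\}}g,\ \log\frac{\min\{c,n-c\}}g\right\}\right).$$

*Proof of Theorem 1.3.* Let $I=\mathrm{IC}(f)+1$. Take a protocol $\pi$ with error $0.01$ and information cost $O(I)$ under every distribution, and precede it by a public random permutation. Its acceptance probability $\varphi$ then depends only on the four *cells* $n_{00},n_{01},n_{10},n_{11}$, which count the coordinates with each pair of values.

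A *shift* by $d$ adds $d$ to $n_{00}$ and $n_{11}$, and subtracts $d$ from the other two cells. It preserves both weights. It is *feasible* if all cells stay nonnegative. Let $w$ be the least sum of two cells, that is, the least of
$$|x|,\quad|y|,\quad\Delta,\quad n-|x|,\quad n-|y|,\quad n-\Delta.$$

If a feasible shift changes $\varphi$ by more than $0.1$, then constantly many runs of $\pi$ solve the problem of Lemma 4.1 with $g=|d|$ and $c=\Delta-d$. Let $\kappa=1/(CI)$ for a large constant $C$. A feasible shift therefore changes $\varphi$ by at most $0.1$ whenever
$$|d|\le\kappa w\qquad\text{or}\qquad\min\{c,n-c\}\ge2^{1/\kappa}|d|.\tag{7}$$

**Choosing a shift.** The players first agree on a cell and a value $v$, such that setting that cell to $v$ is a feasible shift satisfying (7). This takes $\mathrm{poly}(I,\log\log n)$ bits and has small constant error.

Let $\kappa'=\kappa/C$. They estimate the six quantities above within factors $1\pm\kappa'$. For the two distances, they use binary search over scales with the gap test of [KOR00]. They pick the quantity with the least estimate. After complementing inputs or exchanging roles, one of the following cases holds.

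*The quantity is $\Delta$.* The weights differ by at most $\Delta$. Alice rounds $|x|$ to precision about $\kappa'\Delta$, and sends the rounded value modulo $O(1/\kappa')$. This gives $n_{10}=(\Delta+|x|-|y|)/2$ and $n_{01}$ within $O(\kappa'w)$.

*The quantity is $|x|$, and $|y|\le n/2$.* If the estimates show that $|y|\ge2^{1+1/\kappa}|x|$, take the cell $n_{11}$ and $v=0$. This shift is feasible, $|d|\le|x|$, and both $c$ and $n-c$ are at least $|y|-|x|$. So (7) holds.

Otherwise $|y|\le2^{O(1/\kappa)}|x|$. Take public random sets of density about $\kappa'/(|x|+|y|)$. With $O(1/\kappa)$ expected bits, Alice names the first set that meets her support in exactly one coordinate. This set meets Bob's support with probability $n_{11}/|x|\pm O(\kappa')$. So $O(\kappa'^{-2})$ repetitions give $n_{11}$ and $n_{10}$ within $O(\kappa'w)$. If $|x|=0$, both cells are already known.

When two cells have been estimated in this way, take the one with the smaller estimate, and round that estimate to a nonnegative integer $v$. Then $|d|\le\kappa w$. The chosen cell is at most $0.6w$, so every other cell is at least $0.4w$, and the shift is feasible.

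**Reducing to the weights.** After complementing inputs, we may assume that the chosen cell is $n_{11}$. The players form
$$\tilde x=1^{|x|}0^{n-|x|},\qquad\tilde y=1^v0^{n-|y|}1^{|y|-v}.$$
This pair has exactly the shifted cells. So $\varphi(\tilde x,\tilde y)$ is at least $0.89$ if $f(x,y)=1$, and at most $0.11$ if $f(x,y)=0$.

For fixed $v$, deciding between these cases is a partial function of $(|x|,|y|)$. Its inputs have $\lceil\log(n+1)\rceil$ bits, and $\pi$ computes it with information cost $O(I)$. By Corollary 1.2, it takes $\mathrm{poly}(I)+O((\log n)^{1/3+\gamma})$ bits. This also absorbs the cost of choosing the shift. ∎

## 5 Conclusion

We showed that information cost and input length together bound communication, with a polynomial dependence on the first and a sublinear dependence on the second. Several questions remain.

- **[Dependence on the input length]** Is $\mathrm R(f)\le\mathrm{poly}(\mathrm{IC}(f),\log n)$ for every Boolean function? Our proof simulates the entire transcript and never uses that the output is a single bit.
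- **[Optimal exponents]** We have no matching lower bound. Can either term of $n^{1/3}I^{2/3}+I^2$ be reduced? Removing the second would show that linear communication complexity forces nearly linear information complexity.
- **[Quantum protocols]** Does an analogue of Theorem 1.1 hold for quantum information cost?
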